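# Logarithmic scaling to all orders in the collapse of a laser beam in Kerr media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider collapse in the two-dimensional cubic nonlinear Schrödinger equation at powers slightly above critical. The loglog law for the beam width, $L^2\simeq 2\pi(z_c-z)/\ln\ell$ with $\ell=|\ln(z_c-z)|$, is a theorem, but its corrections have been derived only formally. We prove that every finite-energy loglog collapse in this range obeys $2\pi(z_c-z)/L^2=X(\ell)+O((\ln\ell)^C/\ell)$, where $X$ is a universal function given by a quadrature. No symmetry or adiabaticity is assumed. The law contains the corrections of all orders in $1/\ln\ell$. Its remainder is optimal up to the power of $\ln\ell$.

## I. Introduction and the main result

Stationary self-focusing in a Kerr medium is governed by the nonlinear Schrödinger equation (NLSE)
$$i\partial_z\psi+\nabla^2\psi+|\psi|^2\psi=0,\qquad {\bf r}\in\mathbb R^2. \tag{1}$$
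It conserves the power $N=\int|\psi|^2$, the Hamiltonian $H=\int(|\nabla\psi|^2-\frac12|\psi|^4)$ and the momentum ${\rm Im}\int\bar\psi\nabla\psi$. A Galilean tilt removes the momentum, so we take it to be zero. The ground state $R(\rho)>0$ solves $\nabla^2R-R+R^3=0$, decays as $A_R\rho^{-1/2}e^{-\rho}$, and carries the critical power $N_c$.

A beam with $N>N_c$ can contract to a point at a finite distance $z_c$. Refs. [1,2] predicted that its width obeys
$$L^2\simeq\frac{2\pi(z_c-z)}{\ln\ell},\qquad \ell\equiv|\ln(z_c-z)|. \tag{2}$$
The mechanism is the tunneling of power out of the collapsing core [3]. Perelman [4] constructed such solutions in one dimension. Merle and Raphaël [5–7] proved (2), with $L=\|\nabla R\|_2/\|\nabla\psi\|_2$, for an open set of $H^1$ data with $N_c<N<N_c+\alpha$ and small $\alpha$. This set includes all such data with $H<0$. We call solutions in this range that satisfy (2) *loglog solutions*. Kwak and Kwon [8] recently obtained an averaged loglog bound for radial solutions of any power. All these theorems concern the leading order.

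Lushnikov, Dyachenko and Vladimirova [9] showed that (2) is accurate only at unattainable amplitudes. They derived a formula with corrections through order $(\ln\ell)^{-2}$ in the denominator of (2), which agreed well with their simulations. Their derivation assumes adiabatic evolution and keeps the tunneling prefactor at leading order. Chapman et al. [10] developed a formal normal form whose prefactors can be expanded further. To our knowledge, no correction to (2) has been proved for Eq. (1).

Here we prove a law that contains all these corrections. For small $\beta>0$ put $b=\sqrt\beta$ and $\rho_b=2/b$. Let $V(\beta,\rho)$ be the radial solution near $R$ of
$$\nabla^2V-V+V^3+\tfrac{\beta}{4}\rho^2V=0\quad(\rho<\rho_b),\qquad V(\beta,\rho_b)=0. \tag{3}$$
Let $I(\beta,\rho)$ be the regular radial solution of the same equation without the cubic term, with $I(\beta,0)=1$ and no condition at $\rho_b$. Define
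$$N_b(\beta)=2\pi\int_0^{\rho_b}V^2\rho\,d\rho,\qquad \sigma(\beta)=\int_0^{\rho_b}IV^3\rho\,d\rho. \tag{4}$$
With $N_b'=dN_b/d\beta$ and a fixed large $x_*$, define $X(\ell)$ by
$$\ell=2\pi\int_{x_*}^{X}\frac{N_b'(\pi^2/x^2)}{\sigma(\pi^2/x^2)^2}\,\frac{e^x}{x^4}\,dx. \tag{5}$$

**Theorem.** *There are $\alpha>0$ and $C>0$ such that the following holds for every loglog solution as $z\to z_c$. There are parameters $L,b,\gamma,{\bf r}_0$, with $b\to0^+$, for which*
$$Le^{-i\gamma}\psi({\bf r}_0+Ly,z)=e^{-ib\rho^2/4}V(b^2,\rho)+O(b^{-C}e^{-\pi/b}),\qquad\rho=|y|, \tag{6}$$
*in $H^1$ on each fixed disc. With $d\tau=dz/L^2$ and $\beta=b^2$, they satisfy*
$$\frac{L_\tau}{L}=-b+O(b^{-C}e^{-3\pi/2b}),\qquad \beta_\tau=-\frac{2\pi^2\sigma^2}{N_b'}e^{-\pi/b}+O(b^{-C}e^{-3\pi/2b}). \tag{7}$$
*The width obeys*
$$\boxed{\ \frac{2\pi(z_c-z)}{L^2}=X(\ell)+O\!\left(\frac{(\ln\ell)^C}{\ell}\right).\ } \tag{8}$$
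*With an error of the same form,*
$$(z_c-z)\int|\nabla\psi|^2d{\bf r}=\frac X2\int_0^{X\cdot 2/\pi}V(\pi^2/X^2,\rho)^4\rho\,d\rho+O\!\left(\frac{(\ln\ell)^C}{\ell}\right). \tag{9}$$
*No function of $\ell$ in place of $X$ makes the error in (8) equal to $o(1/\ell)$ for all loglog solutions.*

Equation (9) does not depend on how the width is defined. To expand (8), put
$$M=\tfrac14\int_0^\infty\rho^3R^2d\rho,\qquad\tilde M=\frac{2A_R^2}{M},\qquad \ell_1=\ln\frac{\tilde M\ell}{4\pi^3},\qquad \ell_2=\ln\ell_1.$$
Then $X$ has a complete asymptotic series, which begins
$$X=\ell_1+4\ell_2+\frac{16\ell_2-4}{\ell_1}+\frac{-32\ell_2^2+80\ell_2-28-\pi^2(c_1-2\sigma_1)}{\ell_1^2}+\dots \tag{10}$$
Here $c_1$ is the core-power coefficient of Ref. [9], and $\sigma_1$ is the integral (24) below. The error in (8) is smaller than every term of this series. Thus the formula of Ref. [9] is exact through order $1/\ell_1$. At the next order its $c_1$ must be replaced by $c_1-2\sigma_1$.

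The proof uses the spectral property, established with numerical assistance in Refs. [11,12], on which the proof of (2) also rests. Several ideas come from earlier work. The modulated decomposition, the outgoing tail, and the combination of a virial form with the power flux are due to Merle and Raphaël [5,7]. Outgoing profiles were constructed by matching in Ref. [13]. Energy functionals for the remainder appear in Ref. [14] and, for a linearized supercritical problem, in Ref. [15].

The new step is a profile accurate enough that the remainder is $e^{-3\pi/2b}$, up to powers of $b$. This is far below the tail amplitude $e^{-\pi/2b}$, so the flux can be computed rather than only bounded.

Section II constructs this profile. Section III shows that loglog solutions follow it and derives the reduced equations. Section IV solves those equations, and Section V discusses the scope of the result.

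## II. Radiating profile and the tunneling rate

### A. Notation and coercivity

Throughout, $b$ is small and $\omega=e^{-\pi/b}$. A dot denotes $\partial_b$. We write $\Lambda=1+y\cdot\nabla$, $f(u)=|u|^2u$ and $\langle g,h\rangle={\rm Re}\int g\bar h\,dy$. The function $\chi_0$ is smooth and nonincreasing, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$.

The symbol $\tilde O(h)$ denotes a quantity bounded by $Cb^{-C}h$. In this section such a bound includes all derivatives in $b$ and $y$, with $C$ depending on their order. For $\rho\ge\rho_b$ the spatial derivatives are taken as powers of $\rho\partial_\rho$.

We use the norm $\|h\|^2=\int(|\nabla h|^2+e^{-\rho}|h|^2)$ and the two-dimensional Hardy inequality
$$\int\frac{|h|^2}{(2+\rho)^2\ln^2(2+\rho)}\le C\int|\nabla h|^2+C\int_{\rho<1}|h|^2. \tag{11}$$

Let $\mathcal L_+=-\nabla^2+1-3R^2$ and $\mathcal L_-=-\nabla^2+1-R^2$. On radial functions $\mathcal L_+$ has one negative eigenvalue and no kernel, while $\mathcal L_-\ge0$ has kernel spanned by $R$ [16]. Let $\phi$ run over $R,\ \Lambda R,\ y_jR,\ i\Lambda R,\ i\Lambda^2R,\ i\partial_jR$. For $h=h_1+ih_2\in H^1$,
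$$\langle\mathcal L_+h_1,h_1\rangle+\langle\mathcal L_-h_2,h_2\rangle\ge c\|h\|_{H^1}^2-C\sum\langle h,\phi\rangle^2, \tag{12}$$
$$\mathcal H(h)\equiv\int\left[|\nabla h|^2+\rho RR'(3h_1^2+h_2^2)\right]\ge c\|h\|^2-C\sum\langle h,\phi\rangle^2. \tag{13}$$
Inequality (12) is classical [16], and (13) is the spectral property [11,12]. Both are usually stated for $h$ orthogonal to all $\phi$. Projection gives the forms above.

Inequalities of type (12) can be localized. Let $w\ge0$ equal $1+o(1)$ on $\rho\le b^{-1/2}$, and put $Q_w(h)=\int(|\nabla h|^2+w|h|^2)$. Then we may replace the constant 1 in $\mathcal L_\pm$ by $w$, and $\|h\|_{H^1}^2$ by $Q_w(h)$. Indeed, (12) bounds the potential terms by $(1-c)\|h\|^2_{H^1}+C\sum\langle h,\phi\rangle^2$. Apply this to $\chi_0(2b^{1/2}\rho)h$, whose squared $H^1$ norm is at most $(1+o(1))Q_w(h)$. The discarded terms are $o(1)Q_w(h)$ by (11).

Now let $\mathcal L_b=-\nabla^2+1-\beta\rho^2/4$ act on radial functions on the disc $\rho<\rho_b$, with Dirichlet conditions. Take $w=1-\beta\rho^2/4$. The Poincaré inequality gives $Q_w(h)\ge b^2\|h\|_2^2$. Suppose $U$ is real and radial, with
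$$|U-3R^2|\le o(1)(e^{-\rho/2}+b^2).$$
By localization and min–max, all eigenvalues of $\mathcal L_b-U$ but the lowest exceed $cb^2$. The lowest is below $-c$, as one sees by testing with a cutoff of $R$. Therefore
$$\|(\mathcal L_b-U)^{-1}\|_{L^2\to H^2}\le Cb^{-2}. \tag{14}$$
If $U$ is instead close to $R^2$ in the same sense, all eigenvalues but the lowest again exceed $cb^2$.

### B. Solutions of the linear equation

On the disc we have $0\le1-\beta\rho^2/4\le1$. The Riccati equation for $I'/I$ then gives $0\le I'\le I$, so $1\le I\le e^\rho$. A regular solution of $\mathcal L_bh=g$ with $h(0)=0$ satisfies
$$(h/I)'=-\frac1{\rho I^2}\int_0^\rho Ig\,\rho'd\rho'.$$
By induction, $|\partial_\beta^jI|\le C_j\rho^{4j}I$. Hence all derivatives of $I$ are $\tilde O(I)$.

The outgoing solution is $K=e^{ib\rho^2/4}\zeta$, where
$$\zeta=\tfrac12\Gamma(s)\,{\rm U}(s,1,-ib\rho^2/2)=\frac12\int_{\mathcal C}e^{ib\rho^2t/2}\Big(\frac t{1+t}\Big)^{s}\frac{dt}t,\qquad s=\frac12+\frac i{2b}. \tag{15}$$
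Here ${\rm U}$ is Tricomi's function, and $\mathcal C$ runs from $0$ to $i\infty$ in the upper half-plane [17]. The function $\zeta$ solves $\nabla^2\zeta-\zeta+ib\Lambda\zeta=0$. As $\rho\to0$,
$$K=-\tfrac12\left[\ln(b\rho^2/2)-i\pi/2+\Gamma'(s)/\Gamma(s)+2\gamma_E\right]+o(1),$$
and ${\rm Im}\,\Gamma'(s)/\Gamma(s)=\frac\pi2\tanh\frac{\pi}{2b}$ [17]. So ${\rm Im}\,K$ is a regular solution, and we obtain the exact relations
$${\rm Im}\,K=\kappa I,\quad \kappa=\frac{\pi/2}{1+e^{\pi/b}},\quad \rho(KI'-IK')=1,\quad \rho\,{\rm Im}(\bar KK')=\kappa. \tag{16}$$

Next we show that
$$\zeta=\tilde O(\omega^{1/2}/\rho),\qquad \rho_b\le\rho\le2/\omega. \tag{17}$$
The integrand of (15) has modulus
$$|t(1+t)|^{-1/2}\exp\Big[-\frac1{2b}\Big(b^2\rho^2\,{\rm Im}\,t+\arg\frac t{1+t}\Big)\Big].$$
Take $\mathcal C$ straight from $0$ to $-\frac12+ib$, and then vertical.

On the first part, $\arg\frac t{1+t}\ge\pi-4b$ and ${\rm Im}\,t\ge b|t|$. Its contribution is at most $C\omega^{1/2}/(b\rho)$.

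On the second part, $t=-\frac12+iv$ with $v\ge b$. There
$$\arg\frac t{1+t}=\pi-2\arctan2v\ge\pi-b^2\rho^2(1-b^2)v.$$
Its contribution is at most $C\omega^{1/2}/(b^3\rho^2)$.

Derivatives insert powers of $\rho^2t$, $1/b$ and $\ln\frac t{1+t}$. These cost only powers of $1/b$ and of $\ln\rho\le C/b$, which proves (17).

Combining (16), (17) and $I'\le I$, we find
$$I(\rho_b)=\tilde O(\omega^{-1/2}),\quad \frac1{I(\rho_b)}=\tilde O(\omega^{1/2}),\quad k\equiv\frac{K(\rho_b)}{I(\rho_b)}=\tilde O(\omega),\quad {\rm Im}\,k=\kappa. \tag{18}$$

The solution vanishing at $\rho_b$ is
$$K_D=K-kI=I\int_\rho^{\rho_b}\frac{d\rho'}{\rho'I^2}\le \frac{\ln(\rho_b/\rho)}{I}.$$
The Dirichlet inverse of $\mathcal L_b$ has kernel $I(\rho_<)K_D(\rho_>)$ with respect to $\rho'd\rho'$. Since $I$ is increasing and $\int_0^{\rho_b}\ln(\rho_b/\rho')\rho'd\rho'=b^{-2}$,
$$\|I\mathcal L_b^{-1}g\|_\infty\le b^{-2}\|Ig\|_\infty. \tag{19}$$

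### C. The core

Substituting $\sum\beta^jR_j$ into the differential equation (3) gives $R_0=R$, $\mathcal L_+R_1=\rho^2R/4$, and so on. Each $R_j$ is uniquely determined, and it and its derivatives are $O(e^{-3\rho/4})$. Let $V^{(n)}=\sum_{j\le n}\beta^jR_j$ and $\theta=\chi_0(\rho-\rho_b+2)$.

The function $\theta V^{(n)}$ satisfies (3) up to $O(\beta^{n+1})$ in $L^2$. For $n\ge2$, (14) and the contraction principle give a solution within $O(\beta^n)$ of it in $H^2$.

This solution is unique in the ball $\|V-R\|_\infty\le b^{3/2}$. Indeed, the difference of two solutions $V,\hat V$ is annihilated by $\mathcal L_b-(V^2+V\hat V+\hat V^2)$, to which (14) applies. Hence $V$ is independent of $n$ and smooth in $b$, and
$$\|V-V^{(n)}\|_\infty=O(\beta^{n+1})\quad\text{for every }n. \tag{20}$$

For $\rho\ge4\ln(1/b)$, (20) gives $b^{-2}V^2\le\frac12$. For smaller $\rho$ we have $I|V|^3\le Cb^{-4}$. Applying (19) to $V=\mathcal L_b^{-1}V^3$ gives $\|IV\|_\infty\le Cb^{-6}$.

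Now let $h$ solve the Dirichlet problem $(\mathcal L_b-3V^2)h=g$. Bound $\|h\|_\infty$ by (14), and apply (19) to $h=\mathcal L_b^{-1}(g+3V^2h)$. This yields
$$\|Ih\|_\infty\le Cb^{-C}\|Ig\|_\infty. \tag{21}$$
The operator $\mathcal L_b-V^2$ annihilates $V$, and its other eigenvalues exceed $cb^2$. So (21) holds for it too, when $g$ and $h$ are orthogonal to $V$.

These bounds extend to derivatives. Spatial derivatives follow from elliptic regularity on unit balls, on which $I$ varies by a bounded factor. For $b$-derivatives, rescale to the unit disc and differentiate the equation, together with the constraint $h\perp V$ if it is present. This gives Dirichlet problems for the same operators, whose right sides involve only lower $b$-derivatives. By induction,
$$V=\tilde O(1/I), \tag{22}$$
and both inverses preserve the class $\tilde O(1/I)$.

Interpolation between (20) and these polynomial bounds shows that the series for $V$ may be differentiated term by term. In the integral for $\sigma$, the error caused by replacing $V$ by $V^{(n)}$ is at most $C_nb^{2n-C}$, with $C$ independent of $n$. The function $I$ can be expanded by Taylor's formula and the bounds on $\partial_\beta^jI$. We obtain complete asymptotic series
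$$N_b'\sim2\pi M(1+c_1\beta+\dots),\qquad \sigma\sim\sqrt{2/\pi}\,A_R(1+\sigma_1\beta+\dots). \tag{23}$$

The first constant follows from $\mathcal L_+\Lambda R=-2R$, which gives $\int RR_1\rho\,d\rho=M/2$. The second follows from $R=(1-\nabla^2)^{-1}R^3\sim\sigma(0)K_0(\rho)$. Here $K_0$, and $I_0,I_1$ below, are modified Bessel functions. Solving for $\partial_\beta I$ at $\beta=0$ gives
$$\sigma_1=\frac{\sqrt{\pi/2}}{A_R}\int_0^\infty\Big[3I_0R^2R_1-\frac{\rho^3I_1-\rho^2I_0+2\rho I_1}{24}R^3\Big]\rho\,d\rho. \tag{24}$$

### D. Matching to the tail

We seek a profile $W$ which nearly solves the rescaled NLSE when $b_\tau=-\nu(b)$. Its residual is
$$\Psi=i(\nabla^2W-W+f(W))-b\Lambda W+\nu\dot W.$$
For $W=e^{-ib\rho^2/4}Z$ this becomes
$$\Psi=ie^{-ib\rho^2/4}\left[-\mathcal L_bZ+f(Z)-i\nu\dot Z-\nu\rho^2Z/4\right].$$

In the disc take $Z_{\rm in}=V+\sigma kI+Y_1+iY_2$, where $Y_{1,2}$ solve the Dirichlet problems
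$$(\mathcal L_b-3V^2)Y_1=3\sigma({\rm Re}\,k)V^2I-\tfrac14\nu\rho^2V,\qquad (\mathcal L_b-V^2)Y_2=\sigma\kappa V^2I-\nu\dot V,$$
with $Y_2\perp V$. Since $\langle V,\dot V\rangle=bN_b'$, the second problem is solvable exactly when
$$\nu=\frac{2\pi\kappa\sigma^2}{bN_b'}. \tag{25}$$
We adopt this value. Then $\nu\asymp\omega/b$ and $Y_{1,2}=\tilde O(\omega/I)$.

The equations for $Y_{1,2}$ cancel all terms of $\Psi$ that are of first order in $\nu$ and $Z_{\rm in}-V=\tilde O(\omega I)$. By (18) and (22), the remaining terms are $\tilde O(\omega^2I+\omega^3I^3)=\tilde O(\omega^{3/2})$.

The Green's representation of $V$ shows that $V-\sigma K_D$ has zero Cauchy data at $\rho_b$. It solves $\mathcal L_bh=V^3$, so it is $\tilde O(\omega^{3/2})$ on $[\rho_b-1,\rho_b]$. The same is therefore true of
$$Z_{\rm in}-\sigma K=V-\sigma K_D+Y_1+iY_2.$$
We can thus join the two pieces:
$$W=\chi_0(\omega\rho)\,e^{-ib\rho^2/4}\left[\theta Z_{\rm in}+(1-\theta)\sigma K\right]. \tag{26}$$

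For $\rho\ge\rho_b$, the residual consists of $if(W)+\nu\dot W=\tilde O(\omega^{3/2}/\rho)$ and of cutoff terms. The latter are $\tilde O(\omega^{1/2}/\rho)$ and are supported where $1\le\omega\rho\le2$. Consequently
$$\|\Psi\|_\infty+\|\nabla\Psi\|_2=\tilde O(\omega^{3/2}), \tag{27}$$
and the same holds for $\dot\Psi$.

Let $E(u)=\int(\frac12|\nabla u|^2-\frac14|u|^4)$, so that $E'(u)=-\nabla^2u-f(u)$. Pairing $\Psi$ with $E'(W)$ gives
$$2bE(W)=\nu\,\partial_bE(W)-\langle E'(W),\Psi\rangle.$$
This identity and its $b$-derivative first give $E(W),\ \partial_bE(W)=\tilde O(\omega)$. Using the identity once more, we get
$$E(W)=\tilde O(\omega^{3/2}). \tag{28}$$

Finally, put $\hat W=e^{-ib\rho^2/4}R$. By (17) and the series for $V$, each of $W-\hat W$, $\Lambda(W-\hat W)$, $\nabla(W-\hat W)$ and $b(\dot W+i\rho^2R/4)$ is bounded, for every $j$, by
$$C_jb^2(1+\rho)^{-j}+Cb^{-C}\omega^{1/2}\rho^{-1}{\bf 1}_{\{\rho_b\le\rho\le2/\omega\}}. \tag{29}$$
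Their gradients obey the same bound with $\rho^{-2}$ in place of $\rho^{-1}$.

## III. Reduction of NLSE to ODEs for $L(z)$ and $b(z)$

### A. Modulation equations

Write
$$\psi=\frac{e^{i\gamma}}L\,u\Big(\frac{{\bf r}-{\bf r}_0}L,\tau\Big),\qquad u=W+\varepsilon,\qquad \varepsilon\perp\Lambda R,\ y_jR,\ i\Lambda^2R,\ i\Lambda R. \tag{30}$$
As $b\to0$, the variations of $\varepsilon$ with respect to $(\ln L,{\bf r}_0/L,\gamma,b)$ tend to $\Lambda R,\ \partial_jR,\ -iR,\ i\rho^2R/4$. Their pairings with the functions in (30) form a triangular matrix with diagonal
$$\|\Lambda R\|_2^2,\qquad -N_c/2,\qquad \|\Lambda R\|_2^2,\qquad -\|\rho R\|_2^2/4.$$
So (30) locally determines $C^1$ parameters.

We first work on an interval where
$$0<b<2b_1,\qquad\|\varepsilon\|\le b^{10},\qquad L\le\omega, \tag{31}$$
with $b_1$ small in terms of $\alpha$ and $|H|$. Let $\eta=b^{-C_1}\omega^{3/2}$, where $C_1$ is fixed and large enough to absorb the powers of $b$ arising from (27) and (28).

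Conservation of power and $\|W-R\|_2=O(b)$ give $\|\varepsilon\|_2\le\delta\equiv2\sqrt\alpha$. By the Gagliardo–Nirenberg inequality, (11) and (29),
$$\|\varepsilon\|_4^2\le C\delta\|\varepsilon\|,\qquad\|g\varepsilon\|_2\le C\|\varepsilon\|\quad\text{for }g=W,\ \Lambda W,\ \nabla W,\ \dot W. \tag{32}$$

Put $G=-\nabla^2\varepsilon-f(W+\varepsilon)+f(W)$. Equation (1) becomes
$$\varepsilon_\tau=-i(G+\varepsilon)-b\Lambda\varepsilon+m_1\Lambda u+m_2\cdot\nabla u-im_3u-m_4\dot W+\Psi, \tag{33}$$
where
$$m_1=L_\tau/L+b,\qquad m_2=\partial_\tau{\bf r}_0/L,\qquad m_3=\gamma_\tau-1,\qquad m_4=b_\tau+\nu.$$

Expand $E(u)=L^2H/2$ about $W$, and use (28), (29) and (32). Since $E'(\hat W)=-R+O(b)$, we obtain
$$|\langle\varepsilon,E'(\hat W)\rangle|\le C(b^2\|\varepsilon\|+\eta),\qquad|\langle\varepsilon,R\rangle|\le C(b\|\varepsilon\|+\eta). \tag{34}$$
Vanishing of the momentum gives $2\langle i\partial_j\varepsilon,W\rangle=-\langle i\partial_j\varepsilon,\varepsilon\rangle$. Hence
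$$|\langle\varepsilon,i\partial_jR\rangle|\le C(b+\delta)\|\varepsilon\|. \tag{35}$$

Differentiate the orthogonality conditions using (33). Inverting the triangular matrix gives the first estimate in
$$|m|\le C(\|\varepsilon\|+\eta),\qquad|m_2|\le C(\delta\|\varepsilon\|+\eta),\qquad|m_4|\le C(b\|\varepsilon\|+\eta). \tag{36}$$
In the equation obtained from $y_jR$, the leading term linear in $\varepsilon$ is $-2\langle\varepsilon,i\partial_jR\rangle$. In the equation obtained from $i\Lambda R$, it is $2\langle\varepsilon,R\rangle$. The other components of $m$ enter these two equations with coefficients $O(b)$. So (34) and (35) give the last two estimates. In particular, $|m|\le Cb^{10}$ and $|b_\tau|\le Cb^{11}$.

### B. Decay of the remainder

Let $\chi=\chi_0(b^2\rho)$ and
$$\mathcal F=\frac12\int(|\nabla\varepsilon|^2+\chi|\varepsilon|^2)-\Phi,\qquad\Phi=\frac14\int(|W+\varepsilon|^4-|W|^4)-\langle f(W),\varepsilon\rangle.$$
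The localized form of (12), together with (32), (34) and (35), gives the lower bound below. Inequality (11) gives the upper bound:
$$c\|\varepsilon\|^2-C\eta^2\le\mathcal F\le b^{-5}\|\varepsilon\|^2. \tag{37}$$

The gradient of $\mathcal F$ in $\varepsilon$ is $G+\chi\varepsilon$. We pair it with each term of (33). The calculation is done for smooth decaying solutions. After the integrations by parts, all terms are continuous in $H^1$, so the resulting identity extends by approximation.

*1. The term $-i(G+\varepsilon)$.* Its contribution is
$$-\langle G,i(1-\chi)\varepsilon\rangle=\langle\nabla\varepsilon,i\varepsilon\nabla\chi\rangle+\langle f(W+\varepsilon)-f(W),i(1-\chi)\varepsilon\rangle.$$
In the last pairing the term of fourth order in $\varepsilon$ vanishes. The other terms contain $W$ on $\rho\ge b^{-2}$ and are $\tilde O(\omega^{1/2})\|\varepsilon\|^2$. Since $|\chi'|/(b\rho)\le Cb^3$, the total is at most
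$$\frac b2\int\rho|\chi'||\varepsilon|^2+Cb^3\|\varepsilon\|^2.$$

*2. The term $-b\Lambda\varepsilon$.* Scaling of $\Phi$ gives
$$\langle\partial_\varepsilon\Phi,\Lambda\varepsilon\rangle=2\Phi-\langle\partial_W\Phi,\Lambda W\rangle.$$
At $W=R$, the quadratic part of $\langle\partial_W\Phi,\Lambda W\rangle-2\Phi$ is the potential term of $\mathcal H$. By (29) and (32), the contribution is
$$-b\mathcal H(\varepsilon)-\frac b2\int\rho|\chi'||\varepsilon|^2+O\big(b(b+\delta)\|\varepsilon\|^2\big).$$
The integral cancels the one in item 1.

*3. The residual.* For any $g$, (11) and (32) give
$$|\langle G+\chi\varepsilon,g\rangle|\le C\|\varepsilon\|\left(\|\nabla g\|_2+\|g\|_\infty+\|(1+\rho)^2\chi g\|_2\right). \tag{38}$$
So $\Psi$ contributes $O(\eta\|\varepsilon\|)$.

*4. Modulation terms acting on $W$.* By (29) and (38), we may replace $\Lambda W,\nabla W,iW$ by the same expressions in $\hat W$, with error $O(b^2\|\varepsilon\|)$. We may replace $\dot W$ by $-i\rho^2R/4$, with error $O(b\|\varepsilon\|)$. For a Schwartz function $g$,
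$$\langle G+\chi\varepsilon,g\rangle=\langle\varepsilon,\hat{\mathcal L}g\rangle+O(b^2\|\varepsilon\|),\qquad\hat{\mathcal L}=E''(\hat W)+1.$$
We have $E'(\hat W)+\hat W=ib\Lambda\hat W+O(b^2)$ in Schwartz space. The symmetries of $E$ and the identity $\mathcal L_-(\rho^2R)=-4\Lambda R$ then give
$$\hat{\mathcal L}\Lambda\hat W=2E'(\hat W)+ib\Lambda^2R+O(b^2),\qquad\hat{\mathcal L}\nabla\hat W=O(b),$$
$$\hat{\mathcal L}(i\hat W)=-b\Lambda R+O(b^2),\qquad\hat{\mathcal L}(-i\rho^2R/4)=i\Lambda R+O(b).$$
By (30) and (34), the coefficients of $m_1$ and $m_3$ are $O(b^2\|\varepsilon\|+\eta)$. Those of $m_2$ and $m_4$ are $O(b\|\varepsilon\|)$. By (36), the total is at most
$$Cb(b+\delta)\|\varepsilon\|^2+C\eta(\|\varepsilon\|+\eta).$$

*5. The remaining terms.* These are the modulation terms acting on $\varepsilon$, and the explicit dependence of $\mathcal F$ on $b$. Scaling, translation and phase invariance transfer the generators from $\varepsilon$ to $W$ in $\Phi$, as in item 2. By (11) and (32), these terms are bounded by
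$$C(b^{-5}|m|+b^{-6}|b_\tau|)\|\varepsilon\|^2\le Cb^5\|\varepsilon\|^2.$$

We add the five contributions and use (13), (34) and (35). For small $\alpha$ and $b_1$,
$$\mathcal F_\tau\le-cb\|\varepsilon\|^2+C\eta^2/b\le-b^7(\mathcal F-\mathcal F_0),\qquad\mathcal F_0\equiv b^{-9}\eta^2.$$
Since $|\partial_\tau\mathcal F_0|\le Cb^9\mathcal F_0$, the function $D=\max(\mathcal F-2\mathcal F_0,0)$ satisfies
$$D_\tau\le-b^7D,\qquad\|\varepsilon\|^2\le C(D+\mathcal F_0). \tag{39}$$

### C. Closing the estimates

Suppose that at one value of $z$ we have
$$b=b_1,\qquad\|\varepsilon\|\le b_1^{13},\qquad L\le\omega. \tag{40}$$
Then $D\le b_1^{21}$ there. Each condition in (31) propagates:

- By (39) and $|b_\tau|\le Cb^{11}$, the ratio $D/b^{21}$ is nonincreasing. Hence $\|\varepsilon\|^2\le Cb^{21}\ll b^{20}$.
- Since $\nu\gg\sqrt{\mathcal F_0}$, (36) and (39) give $b_\tau\le C\sqrt D$. Thus $(b^8)_\tau\le-C'(\sqrt D)_\tau$, and $b\le\frac32b_1$.
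- We have $\partial_\tau\ln(L/\omega)=-b+O(b^9)<0$.
- The bound $|b_\tau|\le Cb^{11}$ gives $b\ge c(1+\tau)^{-1/10}$, with $\tau$ measured from the starting point.

Moreover, $L$ stays bounded below on bounded $\tau$-intervals. So the solution and the bounds (31) continue for all $\tau$, and $\int b^7d\tau=\infty$. From $\partial_\tau(D/\mathcal F_0)\le-\frac12b^7D/\mathcal F_0$ we get $D/\mathcal F_0\to0$. Therefore, for large $\tau$,
$$\|\varepsilon\|+|m|=\tilde O(\omega^{3/2}). \tag{41}$$
In particular, $b_\tau\le-\nu/2$ eventually, so $b$ decreases to zero. Equations (25), (26) and (41) give (6) and (7).

It remains to show that every loglog solution reaches (40). We use the following results of Merle and Raphaël [5–7], reviewed in Ref. [18]. Near $z_c$, a loglog solution has a decomposition like (30), with its own parameters and orthogonality conditions, and with a profile $e^{-ib\rho^2/4}\tilde V$. The function $\tilde V$ is real, radial and supported in $\rho<\rho_b$. It solves (3) up to $O(e^{-c/b})$, and $\|e^{\rho/2}(\tilde V-R)\|_\infty\to0$ as $b\to0$. Their parameters and remainder $\tilde\varepsilon$ satisfy
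$$b\to0^+,\qquad b\ln|\ln L|\ge c,\qquad b_\tau\ge c\|\tilde\varepsilon\|^2-CL^2|H|-e^{-c/b}.$$
The last inequality is their local virial estimate.

Since $b\to0^+$, there is a sequence $z_n\to z_c$ on which $b_\tau\le0$. Along it, $\|\tilde\varepsilon\|\le e^{-c'/b}$ and $L\le\exp(-e^{c/b})$. Applying (14) with $U=V^2+V\tilde V+\tilde V^2$ shows that $\tilde V-V$ is exponentially small in $H^2$. Hence their profile differs from $W$ by $O(e^{-c'/b})$ in the norm $\|\cdot\|$. By the implicit function theorem, an exponentially small change of parameters enforces (30). Thus (40) holds for large $n$.

### D. Power balance

Equation (7) gives $\beta_\tau$ with relative error $\tilde O(\omega^{1/2})$. The power balance improves this to $\tilde O(\omega)$ after a small change of variable.

Let $\mathcal N=\int\chi|u|^2$. From (26), (41) and $V(Z_{\rm in}-V)=\tilde O(\omega)$,
$$\mathcal N=N_b(b^2)+\tilde O(\omega).$$
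Local conservation of power gives exactly
$$\mathcal N_\tau=\int\nabla\chi\cdot\left[2\,{\rm Im}(\bar u\nabla u)+(b-m_1)y|u|^2-m_2|u|^2\right]+b_\tau\int\dot\chi|u|^2.$$
On the support of $\nabla\chi$ we have $W=\sigma\zeta=\tilde O(\omega^{1/2})$. By (41), every term containing $\varepsilon$, $m$ or $b_\tau$ is $\tilde O(\omega^2)$. By (16), on the same set,
$$2\,{\rm Im}(\bar WW')+b\rho|W|^2=2\kappa\sigma^2/\rho.$$
Hence
$$\mathcal N_\tau=-4\pi\kappa\sigma^2+\tilde O(\omega^2).$$

Define $\bar b>0$ by $N_b(\bar b^2)=\mathcal N$. Then $\bar b-b=\tilde O(\omega)$, and (25) gives
$$\bar b_\tau=-\nu(\bar b)\left[1+\tilde O(\omega)\right],\qquad L_\tau/L=-\bar b+\tilde O(\omega). \tag{42}$$

## IV. Asymptotic solution of the reduced equations

Dividing the two equations (42), we get
$$\frac{d\ln L}{d\bar b}=\frac{\bar b}{\nu(\bar b)}+O(\bar b^{-C}).$$
We integrate and then replace $\bar b$ by $b$. This changes the integral by $O(b^{-C})$, because $\bar b-b=\tilde O(\omega)$. Let $\mathcal S(X)$ denote the right side of (5). Inserting (25) and substituting $x=\pi/b$, we obtain
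$$-2\ln L=\mathcal S(\pi/b)+O(b^{-C}). \tag{43}$$
The constant of integration is absorbed in the error.

Next, (41) gives
$$\frac d{dz}\frac{L^2}{2b}=-1+\frac{m_1}b-\frac{b_\tau}{2b^2}=-1+\tilde O(\omega).$$
Since $b$ decreases to zero and $L^2/b\to0$, integration up to $z_c$ yields
$$\frac{2\pi(z_c-z)}{L^2}=\frac\pi b+\tilde O(\omega). \tag{44}$$

Together, (43) and (44) give $\ell=\mathcal S(\pi/b)+O(b^{-C})$. By (23), $\mathcal S'(x)\asymp\mathcal S(x)\asymp x^{-4}e^x$. Therefore
$$\pi/b=X(\ell)+O\big((\ln\ell)^C/\ell\big),\qquad\omega\asymp\ell^{-1}(\ln\ell)^{-4}.$$
With (44), this proves (8). Equation (9) follows from
$$\int|\nabla\psi|^2=H+\frac1{2L^2}\int|u|^4,\qquad\int|u|^4=\int_{\rho<\rho_b}V^4\,dy+\tilde O(\omega).$$

To prove optimality, suppose a function $\hat X$ gives the error $o(1/\ell)$ for all loglog solutions. The scaling $\psi\mapsto\mu\psi(\mu{\bf r},\mu^2z)$ preserves this class and the ratio $(z_c-z)/L^2$. It shifts $\ell$ by $2\ln\mu$. Taking $2\ln\mu=1$ gives $\hat X(\ell+1)-\hat X(\ell)=o(1/\ell)$. Summation then gives $\hat X(n)=o(\ln n)$, which contradicts (2). This completes the proof of the Theorem.

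Finally we expand $X$. By (23),
$$\frac{N_b'}{\sigma^2}\sim\frac{2\pi^2}{\tilde M}\sum_{j\ge0}d_j\beta^j,\qquad d_0=1,\qquad d_1=c_1-2\sigma_1.$$
Repeated integration by parts in (5) gives
$$\frac{\tilde M\ell}{4\pi^3}\sim\frac{e^X}{X^4}\sum_{n\ge0}\frac{p_n}{X^n},\qquad p_n=\sum_{2j\le n}\pi^{2j}d_j\frac{(n+3)!}{(2j+3)!}.$$
Taking logarithms, we get
$$X=\ell_1+4\ln X-\frac4X-\frac{12+\pi^2d_1}{X^2}-\dots$$
Each iteration of this relation gains a factor $1/\ell_1$ in accuracy. So, for every $n$,
$$\frac{2\pi(z_c-z)}{L^2}=\ell_1+4\ell_2+\sum_{j=1}^n\frac{T_j(\ell_2)}{\ell_1^j}+O\Big(\frac{\ell_2^{n+1}}{\ell_1^{n+1}}\Big),$$
where $T_j$ is a universal polynomial of degree at most $j$. The first two are those in (10).

The variable $A$ of Ref. [9] satisfies $\ln A=\ell_1+4\ln3+O(1/\ell)$. Re-expanding (10) in $\ln A$ reproduces the formula of that paper, with $d_1$ in place of $c_1$. The difference arises because the flux $4\pi\kappa\sigma^2$ depends on $\beta$ through $\sigma$ as well as through the tunneling exponent.

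## V. Conclusion

We have proved that the width of every near-critical loglog collapse follows the universal law (8), determined by the stationary problem (3). The adiabatic equations (7) hold pointwise, with exponentially small relative errors. The initial data do not affect any order of the expansion in $1/\ln\ell$. They do affect the law at order $1/\ell$, as the scaling argument shows, and the fitted constants of Ref. [9] enter at that order.

The result is asymptotic as $z\to z_c$ and depends on the numerically assisted spectral property (13). We have not estimated the amplitude at which (8) becomes accurate, and we have not evaluated $\sigma_1$ numerically. Both are needed for a quantitative comparison with simulations or experiments.
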